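\documentclass[a4paper]{amsart}
\usepackage{amsthm, amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}^g}
\newcommand{\EE}{\mathbf{E}^g}
\newcommand{\oP}{\overline{\mathbb{P}}}
\newcommand{\oE}{\overline{\mathbb{E}}}
\newcommand{\ou}{\overline{u}}
\newcommand{\hX}{\hat{X}}
\newcommand{\he}{\hat{\eta}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
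\newcommand{\Asl}{\mathrm{Asl}}
\newcommand{\var}{\mathrm{Var}}
\def\d{{\mathrm{d}}}

\title[Fractional kinetics for a directed polymer]{Fractional kinetics and aging for the Metropolis dynamics of a directed polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A directed polymer of length $L$, with free ends, moves by single-monomer Metropolis updates in a field of independent Gaussian variables, in transverse dimension $d \ge 3$. We obtain the scaling limit of its position at every temperature, on all time scales $e^{\theta L}$ outside a set of exponents $\theta$ of vanishing measure. Throughout the strong disorder phase, and for $\theta$ below a positive threshold, the limit is the fractional kinetics process and the polymer ages according to the arcsine law. In all other cases the limit is Brownian motion. The index of the limit is given by a Legendre transform involving the fractional moments of the partition function. The behaviour of Bouchaud's trap model on $\Z^d$ is thus derived from a short-range many-body dynamics in which no heavy tail is postulated.
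\end{abstract}
\maketitle

\section{Introduction}

We study how a directed polymer wanders through a random medium, and show that on exponential time scales it behaves like the random walk among random traps on $\Z^d$. A \emph{polymer} is a sequence $\gamma = (\gamma_1,\ldots,\gamma_L)$ of points of $\Z^d$, its \emph{monomers}, in which consecutive points are equal or adjacent. We call $\gamma_1$ its \emph{head}. Under $\P$, the environment $g = (g(i,x))_{1 \le i \le L, x \in \Z^d}$ consists of independent standard Gaussian variables. For any array $h$ of this shape, we set $h(\gamma) = \sum_i h(i,\gamma_i)$. Write $\gamma \sim \gamma'$ when two polymers differ in exactly one monomer. Given $\beta > 0$, let $(\eta_t)_{t \ge 0}$ be the Markov chain that jumps from $\gamma$ to $\gamma' \sim \gamma$ at rate
\begin{equation}\label{rates}
\min\big(1, e^{\beta (g(\gamma') - g(\gamma))}\big), \qquad \text{or alternatively} \qquad \big(1 + e^{\beta (g(\gamma) - g(\gamma'))}\big)^{-1}.
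\end{equation}
Everything below holds for both choices. The law of the chain started from $\gamma$ is $\PP_\gamma$, and $X_t$ is the head of $\eta_t$.

The parameters of the limit are static quantities. Let $Z_L = \sum_{\gamma_1 = 0} e^{\beta g(\gamma)}$, and
$$
\ff = \lim_{L \to \infty} \frac1L \E[\log Z_L], \qquad \Lambda(a) = \lim_{L \to \infty} \frac1L \log \E[Z_L^a] - a \ff .
$$
The function $\Lambda$ is convex. For $\theta > 0$, we define
\begin{equation}\label{defrho}
\rho(\theta) = \max_{0 \le a \le 1} \big( a \theta - \Lambda(a) \big).
\end{equation}
The maximum is attained at a single point $\alpha(\theta) \in (0,1]$ (Proposition~\ref{p:scales}), and $\alpha(\theta) < 1$ if and only if $\theta < \theta_* := \Lambda'(1-)$. The threshold $\theta_*$ is positive exactly when $\Lambda(1) > 0$, that is, when the quenched and annealed free energies differ. By \cite{CY,JL}, this happens if and only if $\beta > \beta_c$, where $\beta_c$ is the critical point between weak and strong disorder.

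Let $B$ be a standard Brownian motion in $\R^d$, and $H$ an independent subordinator with Laplace exponent $\lambda^\alpha$. For $\alpha < 1$, the process $B \circ H^{-1}$ is the \emph{fractional kinetics process}. For $\alpha = 1$, it is $B$.

\begin{thm}\label{t:scaling}
Let $d \ge 3$ and $\beta > 0$. There are deterministic sets $\Theta_L \subseteq (0,\infty)$, with $\mathrm{Leb}((0,b) \setminus \Theta_L) \to 0$ for every $b$, that have the following property. Let $\theta_L \in \Theta_L$ converge to $\theta \in (0,\infty)$, and set $T = e^{\theta_L L}$ and $\alpha = \alpha(\theta)$. There is a deterministic $R = e^{L\rho(\theta)/2 + o(L)}$ such that, for every bounded functional $\Phi$ that is continuous for the $J_1$ topology,
$$
\max_{\gamma : \gamma_1 = 0} \Big| \EE_\gamma\big[\Phi\big((R^{-1} X_{Tt})_{t \ge 0}\big)\big] - E\big[\Phi(B \circ H^{-1})\big] \Big| \xrightarrow[L \to \infty]{} 0 \quad \text{in } \P\text{-probability}.
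$$
\end{thm}

The flat stretches of the limit correspond to trapping at the scale of the polymer itself. Let $|\cdot|$ be the supremum norm, and
$\Asl_\alpha(u) = \frac{\sin \alpha \pi}{\pi} \int_0^u y^{\alpha-1}(1-y)^{-\alpha} \d y$.

\begin{thm}\label{t:aging}
In the setting of Theorem~\ref{t:scaling}, assume that $\theta < \theta_*$. For $0 < s < t$,
$$
\max_{\gamma : \gamma_1 = 0} \Big| \PP_\gamma\big[ |X_{tT} - X_{sT}| \le 2L \big] - \Asl_\alpha(s/t) \Big| \xrightarrow[L \to \infty]{} 0 \quad \text{in } \P\text{-probability}.
$$
\end{thm}

For $\theta \ge \theta_*$, the same probability tends to $0$ by Theorem~\ref{t:scaling}. The temperature at which aging appears on these time scales is therefore the static critical temperature. The index $\alpha(\theta)$ depends on the age of the system, and increases to $1$ as $\theta$ approaches $\theta_*$. From then on the polymer diffuses, with a diffusion constant $e^{-L\Lambda(1) + o(L)}$.

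Every $\theta > 0$ is the limit of some sequence $\theta_L \in \Theta_L$. In particular, by monotonicity, $L^{-1} \log \sup_{t \le e^{\theta L}} |X_t|$ converges in probability to $\rho(\theta)/2$ for all $\theta > 0$. We expect that the theorems hold with no exceptional time scale, but do not prove it. Dimensions $1$ and $2$ are not treated.

Bouchaud \cite{Bou} proposed trap models as a coarse description of glassy dynamics. Each trap stands for a metastable state of a large system, and the heavy tail of the depths is an assumption. For elastic objects pinned by impurities, a picture of this kind was put forward in \cite{BBM}. Aging of the directed polymer was observed in simulations, for $d = 1$, in \cite{Bar,Yos}.

The trap model on $\Z^d$ is now well understood. Its scaling limit is a singular diffusion if $d = 1$ \cite{FIN}, and the fractional kinetics process if $d \ge 2$ \cite{BC,BaC,Cer,Mou}. Deriving it from a microscopic dynamics has proved harder. Arcsine aging is known for random hopping dynamics, whose trajectory ignores the energies, in the random energy model \cite{BBG}, in $p$-spin models \cite{BBC}, and for a particle in the planar Gaussian free field \cite{CLMS}. For Metropolis dynamics, it was obtained in \cite{CW,Gay} for the random energy model, where the energies are independent. We know of no earlier derivation of fractional kinetics or of arcsine aging for the Metropolis dynamics of a finite-dimensional, short-range system with many degrees of freedom.

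Our starting point is the strategy of Mourrat \cite{Mou}. One changes time so that the environment viewed by the process is stationary, deduces from a variance estimate that increments are asymptotically independent, and then identifies the limiting L\'evy process. Set
$$
w(\gamma) = e^{\beta g(\gamma) - L \ff}, \qquad \tau_x = \sum_{\gamma_1 = x} w(\gamma).
$$
Let $\he$ be the chain whose rates are those in \eqref{rates} multiplied by $\tau_{\gamma_1}$, and let $\hX$ be its head. Then
\begin{equation}\label{clock}
\eta_t = \he_{A^{-1}(t)}, \qquad \text{where } A(t) = \int_0^t \tau_{\hX_s} \, \d s .
\end{equation}
The normalized partition function $\tau_x$ thus plays the role of a trap depth. Three difficulties arise that have no counterpart in the trap model.

First, the polymer has exponentially many internal states. We show that $\he$ relaxes locally in time $e^{o(L)}$, by constructing canonical paths \cite{DS} that peel the polymer off from its head.

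Second, the model changes with $L$, and our local estimates are only accurate up to factors $e^{o(L)}$. We prove a variance estimate that gains a power of time, and so absorbs these factors. As in quantitative homogenization \cite{GO}, it combines a resampling inequality with Green function bounds. It implies that the L\'evy exponent of $(\hX,A)$ can be read, up to a factor $1+o(1)$, at a subexponential time.

Third, we must show that the Laplace exponent $\psi$ of the clock is locally a power. Large deviations only give $\psi(e^{-\theta L}) = e^{-L\rho(\theta) + o(L)}$, and we have no precise description of how the polymer leaves a trap. We avoid the need for one. Using F\"ollmer's drift \cite{Fol}, familiar from stochastic control \cite{BD,Chen}, we build a \emph{nonnegative} perturbation of the environment that deepens a trap at a known cost. Such a perturbation can only increase the conductances. This yields the one-sided bound $\lambda \psi'(\lambda) \le (\alpha + o(1)) \psi(\lambda)$. Large deviations show that this bound is saturated on average over $\log \lambda$, so it is saturated at most scales.

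Section~\ref{s:env} sets up the stationary process, and section~\ref{s:barriers} bounds the barriers. The variance estimate is proved in section~\ref{s:indep}, and the one-sided bound in section~\ref{s:trap}. The sets $\Theta_L$ are constructed in section~\ref{s:ident}. We obtain convergence from a stationary start in section~\ref{s:joint}, Theorem~\ref{t:scaling} in section~\ref{s:start}, and Theorem~\ref{t:aging} in section~\ref{s:aging}. The appendix contains the static estimates.

\section{The environment viewed by the polymer}\label{s:env}

We fix $d \ge 3$ and $\beta > 0$, and take $L$ large. A deterministic sequence is \emph{negligible} if it is $o(e^{-CL})$ for every $C$. The letter $\ee$ denotes an exponential variable of mean one, independent of everything else.

Let $\mu(\gamma) = w(\gamma)/\tau_{\gamma_1}$. The restriction $\mu_x$ of $\mu$ to $\{\gamma_1 = x\}$ is a probability measure. For $\gamma \sim \gamma'$, let $c(\gamma,\gamma')$ be the rate \eqref{rates} multiplied by $w(\gamma)$. As a function of $(w(\gamma),w(\gamma'))$, this conductance is symmetric, nondecreasing and homogeneous of degree one, and
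\begin{equation}\label{cond}
\tfrac12 \min(w(\gamma),w(\gamma')) \le c(\gamma,\gamma') \le \min(w(\gamma),w(\gamma')).
\end{equation}
The chain $\he$ has rates $c(\gamma,\gamma')/\mu(\gamma)$, so it is reversible for $\mu$. We call its generator $\mathcal{L}$.

Let $\ell = \lfloor L^{1/4} \rfloor$. Cut $\{1,\ldots,L\}$ into consecutive \emph{blocks} $I_1,\ldots,I_p$ with lengths in $[\ell,2\ell]$, and let $w_j(\gamma) = \exp \sum_{i \in I_j} (\beta g(i,\gamma_i) - \ff)$. A \emph{bridge at} $x$ is a piece of polymer whose first and last monomers are at $x$. Let $\zeta_j(x)$ be the sum of $w_j$ over the bridges at $x$ indexed by $I_j$. The next lemma is proved in the appendix.

\begin{lem}\label{l:good}
There is a deterministic $K_0 = e^{o(L)}$, with $K_0 \ge \exp(L^{0.95})$, such that for a given $x$, the following hold outside an event of negligible probability.
\begin{enumerate}
\item[(G1)] $|g(i,x)| \le L^{2/3}$ for all $i$.
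\item[(G2)] $\zeta_j(x) \zeta_{j+1}(x) \cdots \zeta_k(x) \ge 1/K_0$ for all $j \le k$.
\item[(G3)] For some integer $r \in [10L,10L^2]$, one has $\tau_y \le K_0$ whenever $r-2 \le |y-x| \le r+2$.
\end{enumerate}
\end{lem}

We write $K$ for a power of $K_0$ whose exponent depends only on $(d,\beta)$ and may change from line to line. It absorbs powers of $L$ and factors $\exp(C \ell L^{2/3})$. The reference time and length are
$$
m = \exp \sqrt{L \log K_0}, \qquad N_0 = \lceil m^2 \rceil .
$$
They are chosen so that $m = e^{o(L)}$ and $K = m^{o(1)}$.

From now on, the environment is \emph{periodic}. We take an integer $N$ with $N_0 \le N \le e^{O(L)}$, draw independent variables on a box $\T$ of side $N$ around the origin, and repeat them. We return to the original environment in section~\ref{s:start}. Polymers still live on $\Z^d$, but sums of periodic quantities are taken over one period. The environment is \emph{good} if (G1)--(G3) hold at every $x$. These conditions are local, so this fails with negligible probability.

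Let $\Q$ be the law of $(g,\gamma)$ when $\gamma$ is drawn from $\mu_0$, and let $\oP$ be the law obtained by running the chain from this pair. Modulo $N$, the chain $\he$ has the reversible probability measure $N^{-d}\mu$. The law of $g$ is translation invariant, so a functional that is invariant under joint translations of $g$ and of the trajectory has the same annealed law whether we start from $\mu_0$ or from $N^{-d}\mu$. In particular, under $\oP$, the pair $(g,\he_t)$ recentred at $\hX_t$ is a stationary process with marginal $\Q$.

\begin{lem}\label{l:speed}
Uniformly over good environments, initial polymers and $t \le e^{O(L)}$, one has $\sup_{s \le t} |\hX_s - \hX_0| \le K(t+1)$ outside an event of negligible probability.
\end{lem}
\begin{proof}
The head leaves a site $y$ at rate at most $2d\tau_y$, by a jump of size at most $2$. Call a jump slow if it starts from a site where $\tau \le K_0$. By (G3), the head moves by at most $10L^2+2$ from any given time up to and including the next slow jump. The number of slow jumps in a unit of time is dominated by a Poisson variable of mean $2dK_0$, so it exceeds $K_0^2$ with negligible probability. A union bound concludes.
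\end{proof}

\section{Subexponential barriers}\label{s:barriers}

For $k \in \R^d$, let $\omega_k(\gamma) = e^{i k \cdot \gamma_1}$. A function $\vp$ of the polymer is \emph{$k$-periodic} if $\vp/\omega_k$ is periodic. For such functions, $\langle \cdot,\cdot \rangle$, $\|\cdot\|$ and $\|\cdot\|_1$ denote the scalar product and the norms of $L^2(\mu)$ and $L^1(\mu)$ over one period. The Dirichlet form is the sum over edges
$$
\cE(\vp) = \langle -\mathcal{L}\vp,\vp \rangle = \sum_{\gamma \sim \gamma'} c(\gamma,\gamma') |\vp(\gamma) - \vp(\gamma')|^2 .
$$
A subscript $x$ on a quadratic functional, as in $\cE_x$, means that we keep only the terms in which all heads are within distance $5L$ of $x$. Thus $\sum_{x \in \T} \cE_x \le K \cE$.

\begin{prop}\label{p:poincare}
In a good environment, for $|x-y| \le 1$ and any $\vp$,
$$
\iint |\vp(\gamma) - \vp(\gamma')|^2 \, \mu_x(\d\gamma) \mu_y(\d\gamma') \le K \cE_x(\vp).
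$$
\end{prop}
\begin{proof}
Under an auxiliary measure $P$, let $\gamma$ have law $\mu_x$. For each $j$ and each site $z$, let $b_j^z$ be a bridge at $z$ indexed by $I_j$, with law $w_j/\zeta_j(z)$. We take all these independent, and let $b^z$ be the concatenation of $b_1^z,\ldots,b_p^z$. We will show that for $|z-x| \le 1$,
\begin{equation}\label{route}
E|\vp(\gamma) - \vp(b^z)|^2 \le K \sum c(\xi,\xi') |\vp(\xi) - \vp(\xi')|^2,
\end{equation}
where the sum is over edges with heads within $2L$ of $x$. The proposition follows by comparing samples of $\mu_x$ and of $\mu_y$ with $b^x$.

\emph{Changing one block.} Two polymers that differ only in one block can be joined by moves inside that block. Indeed, a move can exchange two consecutive steps of the polymer, or replace two consecutive opposite steps by two null steps. These operations reduce all sequences of steps with given length and sum to a common form. At a free end, the extreme step can also be changed at will. We always use a shortest connection, which has at most $(2d+1)^{2\ell}$ moves.

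\emph{The route.} For $i \in I_k$, let $\xi^i$ be the polymer that agrees with $b^{\gamma_i}$ on the blocks before $I_k$, is constant equal to $\gamma_i$ on $I_k \cap [1,i]$, and agrees with $\gamma$ after $i$. Then $\xi^1 = \gamma$, and $\xi^i$ and $\xi^{i+1}$ agree on the blocks after $I_k$. We go from $\xi^i$ to $\xi^{i+1}$ by changing the blocks $I_k, I_{k-1},\ldots,I_1$ in this order. The intermediate sequences are polymers, because $\gamma_i$ and $\gamma_{i+1}$ are equal or adjacent. We then go from $\xi^L$ to $b^{\gamma_L}$ by changing $I_p$. Finally we follow a shortest lattice path from $\gamma_L$ to $z$. Along each of its edges $(y,y')$, we go from $b^y$ to $b^{y'}$ by changing $I_p,\ldots,I_1$. The whole route has at most $K$ moves, and the head stays within $2L$ of $x$.

\emph{Congestion.} For every polymer $\xi$ on the route, there are $j \le k$ and sites $y,y'$ within $2L$ of $x$ such that
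\begin{equation}\label{pattern}
\xi = b_l^y \text{ on } I_l \ (l<j), \qquad \xi = b_l^{y'} \text{ on } I_l \ (j<l<k), \qquad \xi = \gamma \text{ on } I_l \ (l>k).
\end{equation}
Fix $\xi,j,k,y,y'$. Let $S$ be the sum of $w_1 \cdots w_k$ over the pieces of polymer indexed by $I_1 \cup \cdots \cup I_k$ with head at $x$. Extending each piece by bridges at its last monomer and using (G2), we get $\tau_x \ge S/K_0$. The last condition in \eqref{pattern} therefore has probability at most
$$
\tau_x^{-1} S \prod_{l>k} w_l(\xi) \le K_0 \prod_{l>k} w_l(\xi).
$$
By independence and (G2), the event \eqref{pattern} has probability at most $K_0^3 \prod_{l \ne j,k} w_l(\xi)$. By (G1), this is at most $K w(\xi)$. Summing over $j,k,y,y'$, and using \eqref{cond} and (G1), we find
$$
P[\text{the route visits } \xi] \le K w(\xi) \le K c(\xi,\xi') \qquad \text{for all } \xi' \sim \xi.
$$
The Cauchy--Schwarz inequality along the route gives \eqref{route}.
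\end{proof}

\begin{prop}\label{p:nash}
In a good environment, for $k$-periodic $\vp$, any $x$, and $1 \le r \le N$,
\begin{align}
\mu_x(|\vp|^2) & \le K \big( \cE(\vp) + N^{-d} \|\vp\|^2 \big), \label{trans} \\
\|\vp\|^2 & \le K \big( r^2 \cE(\vp) + r^{-d} \|\vp\|_1^2 \big). \label{nash}
\end{align}
\end{prop}
\begin{proof}
Replacing $\vp$ by $|\vp|$, we may assume that it is periodic. Let $v(x) = \mu_x(\vp)$. By Proposition~\ref{p:poincare}, both $\sum_x \var_{\mu_x}(\vp)$ and $\sum |\nabla v|^2$ are at most $K\cE(\vp)$. On the discrete torus of dimension $d \ge 3$, effective resistances are bounded, so $v(x)^2 \le C \sum |\nabla v|^2 + C N^{-d} \sum v^2$. Comparing $v$ with its averages over boxes of side $\lfloor r \rfloor$ gives $\sum v^2 \le C r^2 \sum |\nabla v|^2 + C r^{-d} (\sum |v|)^2$. The two claims follow.
\end{proof}

\section{Asymptotic independence}\label{s:indep}

Let $k \in \R^d$, $\lambda \ge 0$ and $n \in [1,N]$. We define
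$$
u(\gamma) = \EE_\gamma\big[ e^{i k \cdot (\hX_{n\ee} - \hX_0) - \lambda A(n\ee)} \big], \qquad \ou(n) = \oE[u(\he_0)], \qquad V(n) = \oE|u(\he_0) - \ou(n)|^2 .
$$
On $k$-periodic functions, let $G = (n^{-1} + \lambda\tau - \mathcal{L})^{-1}$, where $\tau$ is multiplication by $\tau_{\gamma_1}$. This operator is self-adjoint, and $\cB(Gf,\vp) = \langle f,\vp \rangle$ for the form
$$
\cB(\vp) = \cE(\vp) + \lambda \sum w |\vp|^2 + n^{-1} \|\vp\|^2 .
$$
By the Feynman--Kac formula, $\|Gf\|_1 \le n\|f\|_1$, and $U := \omega_k u$ equals $n^{-1} G\omega_k$. Hence $U$ minimizes
$$
J(\vp) = \cE(\vp) + \lambda \sum w |\vp|^2 + n^{-1} \|\vp - \omega_k\|^2 ,
$$
and $J(U) = n^{-1}(N^d - \langle U,\omega_k \rangle)$. It follows that $\ou(n) \in (0,1]$, and by translation invariance,
\begin{equation}\label{energy}
\E[J(U)] = N^d \, \frac{1-\ou(n)}{n}, \qquad \E[J_x(U)] \le K \, \frac{1-\ou(n)}{n}.
\end{equation}

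\begin{prop}\label{p:var}
Up to a negligible error that is uniform in $k$, $\lambda$ and $n$,
$$
V(n) \le K n^{-1/5} (1-\ou(n)).
$$
\end{prop}

The proof rests on the following bound, which we establish afterwards.

\begin{lem}\label{l:green}
In a good environment, $\cB_0(Gf) \le K n^{4/5} \|f\|^2$ for all $k$-periodic $f$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{p:var}]
We have $V(n) = \E[\var_{\mu_0}(u)] + \var(\mu_0(u))$. As $|u| \le 1$, environments that are not good contribute negligibly to all the expectations below, and we ignore them. The first term is at most $K(1-\ou(n))/n$, by Proposition~\ref{p:poincare} and \eqref{energy}.

For a given $i$, let a prime indicate that $g(i,0)$ has been resampled, together with its periodic copies. The Efron--Stein inequality and translation invariance give
\begin{equation}\label{ES}
\var(\mu_0(u)) \le \sum_{i=1}^L \E \sum_{x \in \T} |\mu_x(u) - \mu'_x(u')|^2 .
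\end{equation}
The coefficients $c$, $w$ and $\mu$ change only where the heads are within $2L$ of the origin. By (G1), they change by a factor between $1/K$ and $K$. With $\Delta = U - U'$, the sum over $x$ in \eqref{ES} is thus at most
$$
2\|\Delta\|^2 + K \sum_{|x| \le 2L} \var_{\mu'_x}(u').
$$
The second term has expectation at most $K(1-\ou(n))/n$, as before. For the first, we subtract the Euler--Lagrange equations of $U$ and $U'$:
$$
\cB(\Delta,\vp) = (\cE'-\cE)(U',\vp) + \lambda \sum (w'-w) U' \overline{\vp} + n^{-1} \sum (\mu'-\mu)(U'-\omega_k) \overline{\vp}.
$$
By the Cauchy--Schwarz inequality, $|\cB(\Delta,\vp)|^2 \le K J'_0(U') \cB_0(\vp)$. We choose $\vp = G\Delta$, for which $\cB(\Delta,\vp) = \|\Delta\|^2$. Lemma~\ref{l:green} then yields $\|\Delta\|^2 \le K n^{4/5} J'_0(U')$, and \eqref{energy} concludes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:green}]
Let $\Pi_r$ be multiplication by the indicator that the head is within $r$ of $N\Z^d$, and let $\Pi = \Pi_{L^3}$. For $\chi = G\Pi f$, inequality \eqref{trans} gives
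$$
\cB(\chi) = \langle f,\Pi\chi \rangle \le K \|f\| \, \cB(\chi)^{1/2},
$$
so $\cE(\chi) \le K\|f\|^2$. Moreover $\|\chi\|_1 \le n\|\Pi f\|_1 \le Kn\|f\|$. We apply \eqref{nash} with $r = n^{2/5}$. Since $d \ge 3$, we obtain $\|\chi\|^2 \le K n^{4/5}\|f\|^2$. Passing to the adjoint,
\begin{equation}\label{local}
\|\Pi G f\|^2 \le K n^{4/5} \|f\|^2 .
\end{equation}

Now let $\vp = Gf$, take $r$ as in (G3) at the origin, and expand the identity $\cB(\vp,\Pi_r\vp) = \langle f,\Pi_r\vp \rangle$. The terms in which all heads are within $r$ of the origin add up to at least $\cB_0(\vp)$. The other nonzero terms come from edges with $|\gamma_1| \le r < |\gamma'_1|$. On these, $c(\gamma,\gamma') \le K_0 \min(\mu(\gamma),\mu(\gamma'))$ by \eqref{cond} and (G3), and each polymer lies on at most $2d$ of them. Hence $\cB_0(\vp) \le \|f\| \|\Pi\vp\| + K\|\Pi\vp\|^2$, and \eqref{local} concludes.
\end{proof}

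Consider the nonnegative self-adjoint operator $\cH = \omega_k^{-1}(\lambda\tau - \mathcal{L})\omega_k$, acting on functions of $(g,\gamma)$ that are periodic in $\gamma$ and square integrable for $\P(\d g) N^{-d}\mu(\d\gamma)$. Let $\sigma$ be the spectral measure of the constant function $1$. We have $u = (1+n\cH)^{-1} 1$, so $\ou(n)$ and $V(n)$ are the mean and the variance of $(1+ny)^{-1}$ under $\sigma(\d y)$. Also,
$$
e^{-t\cH}1(g,\gamma) = \EE_\gamma\big[ e^{ik \cdot (\hX_t - \hX_0) - \lambda A(t)} \big].
$$
The next statement carries information from time $m$ to exponential times.

\begin{prop}\label{p:propagate}
Let $k,\lambda,n$ depend on $L$, with $n \le N$, $n/m \to \infty$ and $\frac{n}{m}(1-\ou(m)) \to \Psi \in (0,\infty)$. Then $\ou(n) \to (1+\Psi)^{-1}$, and for each $t>0$, the difference $e^{-tn\cH}1 - e^{-t\Psi}$ tends to $0$ in $L^2(\Q)$.
\end{prop}
\begin{proof}
The spectral representation gives $s\,\ou'(s) = -\ou(s)(1-\ou(s)) + V(s)$. Define $Y$ by $\ou(s) = (1+sY(s))^{-1}$. Then
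\begin{equation}\label{ode}
s \frac{\d}{\d s} \log Y(s) = - \frac{V(s)}{\ou(s)(1-\ou(s))} .
\end{equation}
By assumption, $nY(m) \to \Psi$. As $Y$ is nonincreasing, $\ou$ is bounded away from $0$ on $[m,n]$. On this interval, we also have $1-\ou(s) \ge 1-\ou(m) \ge \Psi/(2N)$. We integrate \eqref{ode} using Proposition~\ref{p:var}, and find
$$
0 \le \log \frac{Y(m)}{Y(n)} \le O(K m^{-1/5}) + o(1) \to 0 .
$$
Thus $\ou(n) \to (1+\Psi)^{-1}$. Since $V(n) \to 0$, the variable $ny$ converges to $\Psi$ in $\sigma$-probability. Therefore $\int |e^{-tny} - e^{-t\Psi}|^2 \sigma(\d y) \to 0$, which is the last claim.
\end{proof}

\section{Deepening a trap}\label{s:trap}

In this section, $N = N_0$, $k = 0$ and $n = m$. We study the increasing concave function
$$
\psi(\lambda) = m^{-1} \, \oE\big[1 - e^{-\lambda A(m\ee)}\big].
$$
Let $F = F(g,\lambda) = J(U)$, and let $M = M(g) = \sum_{x \in \T} \tau_x$. By \eqref{energy}, and by differentiating the minimum in $\lambda$,
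\begin{equation}\label{Fpsi}
\E[F] = N_0^d \, \psi(\lambda), \qquad \E\Big[\sum w U^2\Big] = N_0^d \, \psi'(\lambda).
\end{equation}
Testing $J$ on the constants $0$ and $1$ shows that $F \le N_0^d \min(1,\lambda M)$. For $a \in [0,1]$, we have $\E[M^a] \le N_0^d \, \E[\tau_0^a] = e^{L\Lambda(a) + o(L)}$.

\begin{prop}\label{p:LD}
For every $\theta > 0$, one has $\psi(e^{-\theta L}) = e^{-L\rho(\theta) + o(L)}$.
\end{prop}
\begin{proof}
The upper bound follows from $\min(1,\lambda M) \le (\lambda M)^a$. In a good environment, \eqref{trans} gives
$$
F \ge \lambda \tau_0 \, \mu_0(U^2) + K^{-1} \mu_0((1-U)^2) \ge (2K)^{-1} \min(1,\lambda\tau_0).
$$
The lower bound then follows from Lemma~\ref{l:static} of the appendix.
\end{proof}

\begin{prop}\label{p:onesided}
Let $\theta > 0$, and let $\alpha \in (0,1)$ be a maximizer in \eqref{defrho}. For every $\eps > 0$, there is $\kappa > 0$ such that for large $L$,
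$$
\lambda\psi'(\lambda) \le (\alpha+\eps)\psi(\lambda) \qquad \text{whenever } e^{-(\theta+\kappa)L} \le \lambda \le e^{-(\theta-\kappa)L}.
$$
\end{prop}

We deduce this from the next lemma, whose proof is given at the end of the section.

\begin{lem}\label{l:drift}
Let $\alpha \in (0,1)$ and $a > 0$. On an enlarged probability space, there are a random periodic array $h$ and a random variable $\cI$ with the following properties.
\begin{enumerate}
\item $h \ge 0$, and the sum of $h$ over one period is at most $\beta L$.
\item $\cI \le aL$, with equality on the event $\Omega_1 = \{M^\alpha \ge e^{aL}\E[M^\alpha]\}$.
\item $\E[f(g)\cI] = \E[\nabla f(g) \cdot h]$ for every Lipschitz function $f$.
\item $\E[M(g-th)^\alpha e^{t\cI}] \le e^{t^2\beta^2L/2} \, \E[M^\alpha]$ for every $t > 0$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{p:onesided}]
We apply the lemma with $a = \rho(\theta)/2$, which is positive by Lemma~\ref{l:static}. The logarithms of $c$, $w$ and $\mu$ are Lipschitz functions of $g$, hence so is $\log F$. As $F$ is bounded, it is Lipschitz too.

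\emph{The derivative of $F$ along $h$.} We bound $F(g-sh,\lambda)$ from above by using the minimizer $U$ of the environment $g$ as a test function. Since $h \ge 0$, the conductances decrease with $s$. At $s = 0$, the derivative of $w(\gamma)$ is $-\beta h(\gamma) w(\gamma)$, and that of $\mu(\gamma)$ is at most $\beta\mu(\gamma)\mu_{\gamma_1}(h)$. Almost surely, therefore,
$$
\nabla F \cdot h \ge \beta\lambda \sum_\gamma w(\gamma) U(\gamma)^2 h(\gamma) - \frac{\beta}{m} \sum_{x \in \T} \mu_x(h) \, \mu_x((1-U)^2).
$$
Each monomer lies within $L$ of the head, so $\sum_x \mu_x(h) \le K$ by (1). In a good environment, $\mu_x((1-U)^2) \le KF$ by \eqref{trans}, and this quantity is always at most $1$. The last term above thus has expectation at most $K\E[F]/m$ plus a negligible error. This is $o(\E[F])$, by Proposition~\ref{p:LD}. Using (2) and (3), we get
\begin{equation}\label{ibp}
\lambda \, \E\Big[\sum_\gamma w(\gamma) U(\gamma)^2 \beta h(\gamma)\Big] \le (a+o(1)) L \, \E[F].
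\end{equation}

\emph{Polymers that gain little from $h$.} Let $b = a/(\alpha+\eps/2)$. Let $\Gamma_*$ be the set of polymers with $\beta h(\gamma) < bL$, and $M_* = \sum_{\Gamma_*} w$. We have $M(g-th) \ge e^{-tbL} M_*$. Properties (2) and (4), with $t = (a-\alpha b)/\beta^2 > 0$, give
$$
\E[M_*^\alpha ; \Omega_1] \le e^{-\delta_1 L} \, \E[M^\alpha], \qquad \text{where } \delta_1 = \frac{(a-\alpha b)^2}{2\beta^2}.
$$
Since $\Lambda(\alpha) = \alpha\theta - 2a$, outside $\Omega_1$ we have $M \le e^{(\theta - a/\alpha)L + o(L)} \le e^{(\theta-a)L}$. Hence
$$
\E[M ; \Omega_1^c] \le e^{(1-\alpha)(\theta-a)L} \, \E[M^\alpha].
$$
The quantity $\lambda\sum_{\Gamma_*} wU^2$ is at most $\min(F,\lambda M_*)$. We bound it by $N_0^d(\lambda M_*)^\alpha$ on $\Omega_1$, and by $\lambda M$ elsewhere. With $\delta = \min(\delta_1,(1-\alpha)a)$, and for $\lambda$ in the stated range, this gives
$$
\lambda \, \E\Big[\sum_{\Gamma_*} wU^2\Big] \le e^{-(\rho(\theta)+\delta-\kappa)L + o(L)}.
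$$
On the other hand, $\psi(\lambda) \ge e^{-\kappa L}\psi(e^{-\theta L})$ by concavity and monotonicity. If we take $\kappa = \delta/3$, the last display is thus $o(\E[F])$, by Proposition~\ref{p:LD}.

Outside $\Gamma_*$ we have $\beta h(\gamma) \ge bL$. So \eqref{ibp} and \eqref{Fpsi} yield $\lambda\psi'(\lambda) \le (a/b + o(1))\psi(\lambda)$, uniformly over the range of $\lambda$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:drift}]
We realize $g$ as the value at time $1$ of a standard Brownian motion $W$ indexed by $\{1,\ldots,L\} \times \T$, with filtration $(\mathcal{F}_s)$. By It\^o's formula, the martingale $Y_s = \E[M^\alpha \mid \mathcal{F}_s]$ satisfies $\d Y_s = Y_s \, v_s \cdot \d W_s$, where
$$
v_s = Y_s^{-1} \, \E[\nabla(M^\alpha) \mid \mathcal{F}_s] = \alpha\beta \, Y_s^{-1} \, \E[M^\alpha \pi \mid \mathcal{F}_s].
$$
Here $\pi(i,x)$ is the probability, under $w/M$, that $\gamma_i = x$ modulo $N_0$. Thus $v_s \ge 0$ and $\sum_x v_s(i,x) = \alpha\beta$ for every $i$. In particular $v_s \cdot v_s \le \beta^2 L$.

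Let $S$ be the first time at which $\int_0^\cdot v \cdot \d W$ reaches $aL$, or $S = 1$ if there is none. We set
$$
\cI = \int_0^S v_s \cdot \d W_s, \qquad h = \int_0^S v_s \, \d s .
$$
Property (1) is clear. Property (2) holds because $\int_0^1 v \cdot \d W \ge \log(Y_1/Y_0)$. Property (3) follows from the It\^o isometry and the representation $f(g) = \E[f(g)] + \int_0^1 \E[\nabla f(g) \mid \mathcal{F}_s] \cdot \d W_s$. Finally, by Girsanov's theorem, $g - th$ is a standard Gaussian vector under the density $\exp(t\cI - \frac{t^2}{2}\int_0^S v_s \cdot v_s \, \d s)$. This gives (4).
\end{proof}

\section{Identification of the exponent}\label{s:ident}

\begin{prop}\label{p:scales}
The maximizer $\alpha(\theta)$ in \eqref{defrho} is unique and positive. There are sets $\Theta_L$, with $\mathrm{Leb}((0,b) \setminus \Theta_L) \to 0$ for every $b$, such that if $\theta_L \in \Theta_L$ converges to $\theta \in (0,\infty)$ and $T = e^{\theta_L L}$, then
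\begin{equation}\label{regvar}
\frac{\psi(\lambda/T)}{\psi(1/T)} \to \lambda^{\alpha(\theta)} \qquad \text{for every } \lambda > 0 .
\end{equation}
\end{prop}
\begin{proof}
Let $s_L(\theta)$ be the value of $\lambda\psi'(\lambda)/\psi(\lambda)$ at $\lambda = e^{-\theta L}$. It lies in $[0,1]$ by concavity. Proposition~\ref{p:LD} says that
\begin{equation}\label{average}
\int_{\theta}^{\theta'} s_L \to \rho(\theta') - \rho(\theta) \qquad (0 < \theta < \theta').
\end{equation}
Since $\rho(\theta) > 0$, every maximizer is positive. Suppose that $\alpha < \alpha'$ are two maximizers. For any $\eps > 0$, Proposition~\ref{p:onesided} and \eqref{average} give
$$
\alpha'\kappa \le \rho(\theta+\kappa) - \rho(\theta) \le (\alpha+\eps)\kappa,
$$
which is impossible for small $\eps$. The maximizer is therefore unique. (This can also be deduced from the convexity theorem of \cite{Chen}.) It follows that $\alpha(\cdot)$ is continuous and that $\rho' = \alpha$.

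By Proposition~\ref{p:onesided}, and by the bound $s_L \le 1$ where $\alpha = 1$, the positive part of $s_L - \alpha$ tends to $0$ pointwise. By \eqref{average}, the integral of $s_L - \alpha$ over any compact interval of $(0,\infty)$ tends to $0$. Hence $s_L \to \alpha$ in $L^1(0,b)$ for every $b$. By dominated convergence, the function
$$
e_L(\theta) = \int_\R e^{-|y|} \, |s_L(\theta - y/L) - \alpha(\theta)| \, \d y
$$
tends to $0$ in $L^1(0,b)$ as well. We take $\Theta_L = \{\theta > 0 : e_L(\theta) \le \delta_L\}$, where $\delta_L \to 0$ slowly enough. Then \eqref{regvar} holds, because the logarithm of its left side is $\int_0^{\log\lambda} s_L(\theta_L - y/L) \, \d y$.
\end{proof}

\section{Joint convergence of the position and the clock}\label{s:joint}

Write $|\cdot|_2$ for the Euclidean norm. Still with period $N_0$, define
$$
D = (dm)^{-1} \, \oE\big[ |\hX_{m\ee}|_2^2 \, ; \, |\hX_{m\ee}| \le N_0 \big].
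$$
We claim that $D = e^{o(L)}$. The upper bound is clear. For the lower bound, let $f$ be the indicator that the head is at $0$ modulo $N_0$, and take $k = 0$, $\lambda = 0$, $n = m$. In a good environment, \eqref{trans} gives $\langle f,Gf \rangle^2 \le K\cB(Gf) = K\langle f,Gf \rangle$. Thus $\oP[\hX_{m\ee} = 0] \le K/m + o(1)$, and $D \ge 1/(2dm)$.

For the rest of the proof, we fix $\theta_L$, $\theta$, $T$ and $\alpha$ as in Theorem~\ref{t:scaling}, and set
$$
n = 1/\psi(1/T), \qquad R = \sqrt{Dn}, \qquad N = \lceil e^{(\theta+1)L} \rceil .
$$
By Proposition~\ref{p:LD} and monotonicity, $n = e^{L\rho(\theta) + o(L)}$. As $0 < \rho(\theta) \le \theta$, we have $m \ll n \ll N$, and $R$ has the announced size.

\begin{lem}\label{l:exponent}
Let $\xi \in \R^d$ and $\lambda \ge 0$. With period $N$ and parameters $(\xi/R,\lambda/T)$,
$$
\frac{n}{m}(1-\ou(m)) \to \frac{|\xi|_2^2}{2} + \lambda^\alpha .
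$$
\end{lem}
\begin{proof}
By Lemma~\ref{l:speed}, outside a negligible event, the polymer stays within $Km \ll N_0$ of the origin up to time $m\ee$. At a negligible cost, we can thus replace the period by $N_0$ and assume that $|\hX_{m\ee}| \le N_0$. Let $P_1 = 1 - \cos(\xi \cdot \hX_{m\ee}/R)$ and $P_2 = 1 - e^{-\lambda A(m\ee)/T}$. As $\ou(m)$ is real,
$$
1 - \ou(m) = \oE[P_1 + P_2 - P_1P_2].
$$
Since $N_0/R \to 0$, the variable $P_1$ is uniformly small. A Taylor expansion and the symmetries of the lattice give $\oE[P_1] = (1+o(1)) \, mD|\xi|_2^2/(2R^2)$. Finally $\oE[P_2] = m\psi(\lambda/T)$, and \eqref{regvar} concludes.
\end{proof}

\begin{prop}\label{p:tight}
Under $\oP$, the processes $(\hX_{nt}/R)_{t \ge 0}$ are tight for the $J_1$ topology, and their limit points are continuous.
\end{prop}
\begin{proof}
The increments are stationary. By the usual criterion on the modulus of continuity \cite{Bil}, it is enough to prove that for each $\eps > 0$,
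\begin{equation}\label{tight}
\limsup_{L \to \infty} \oP\Big[\sup_{s \le \delta n} |\hX_s| > 3\eps R\Big] = O(\delta^2) \qquad (\delta \to 0).
\end{equation}

\emph{Short times.} We use the forward--backward decomposition of \cite{LZ,NPSS}. Fix a good environment and start the chain modulo $N$ from $N^{-d}\mu$. Let $\Xi_j$ be the representative of $\hX_j - \hX_{j-1}$ modulo $N$ of norm at most $K$, or $0$ if there is none. By Lemma~\ref{l:speed}, it equals the true increment outside a negligible event. It is also an antisymmetric function of $(\he_{j-1},\he_j)$. Let $f(\gamma) = \EE_\gamma[\Xi_1]$. The variables $\Xi_j - f(\he_{j-1})$ are martingale differences. By reversibility, the variables $\Xi_j + f(\he_j)$ are martingale differences in reversed time. The two sums over $j \le t$ add up to $2\sum_{j \le t}\Xi_j + f(\he_t) - f(\he_0)$.

Let $t_0 = \lfloor n^{9/10} \rfloor$. Azuma's inequality and Lemma~\ref{l:speed} now show that
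$$
\sup_{s \le t_0} |\hX_s - \hX_0| \le KL\sqrt{t_0} = o(R)
$$
outside a negligible event. In \eqref{tight}, we may therefore restrict $s$ to multiples of $t_0$, and replace $3\eps$ by $2\eps$.

\emph{Multiples of $t_0$.} Call $\gamma$ \emph{tame} if $\PP_\gamma[|\hX_{\delta n\ee} - \hX_0| > \eps R] \le 1/2$. This probability is at most an absolute constant times the average of $1 - \mathrm{Re}\, u(\gamma)$ over $\xi \in [-1/\eps,1/\eps]^d$, where $u$ has parameters $(\xi/R,0,\delta n)$. By Lemma~\ref{l:exponent} and Proposition~\ref{p:propagate},
\begin{equation}\label{charac}
\ou(\delta n) \to (1+\delta|\xi|_2^2/2)^{-1}.
\end{equation}
For small $\delta$, Proposition~\ref{p:var} and Chebyshev's inequality thus give $\Q[\gamma \text{ is not tame}] = O(Kn^{-1/5})$. There are $O(n^{1/10})$ multiples of $t_0$ in $[0,\delta n]$. With probability tending to one, $\he$ is tame at all of them.

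Let $S$ be the first multiple of $t_0$ at which $|\hX| > 2\eps R$. By the Markov property and the lack of memory of $\ee$,
$$
\oP[S \le \delta n, \ \he_S \text{ tame}] \le 2e \, \oP[|\hX_{\delta n\ee}| > \eps R].
$$
By \eqref{charac}, the last probability converges to $P[|B_{\delta\ee}| > \eps] = O(\delta^2)$.
\end{proof}

\begin{prop}\label{p:joint}
The law of $(X_{Tt}/R)_{t \ge 0}$ under $\PP_\gamma$ converges in $\Q$-probability to the law of $B \circ H^{-1}$. Moreover, under $\oP$, the process $(A(nt)/T)_{t \ge 0}$ converges to $H$ in the sense of finite-dimensional distributions.
\end{prop}
\begin{proof}
Let $0 = t_0 < \cdots < t_r$, $\xi_j \in \R^d$ and $\lambda_j \ge 0$. Consider the expectation under $\PP_\gamma$ of
$$
\prod_{j=1}^r \exp\Big( i\xi_j \cdot \frac{\hX_{nt_j} - \hX_{nt_{j-1}}}{R} - \lambda_j \frac{A(nt_j) - A(nt_{j-1})}{T} \Big).
$$
We condition on the past at time $nt_{r-1}$. By stationarity, Lemma~\ref{l:exponent} and Proposition~\ref{p:propagate}, the last factor can be replaced by $\exp(-(t_r - t_{r-1})(|\xi_r|_2^2/2 + \lambda_r^\alpha))$, with an error that vanishes in $L^1(\Q)$. By induction, the expectation converges in $L^1(\Q)$ to the corresponding one for $(B,H)$.

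Now consider the pair formed by the path $\hX_{n\cdot}/R$ and the values of $A(n\cdot)/T$ at rational times. It is tight under $\oP$, by the above and Proposition~\ref{p:tight}. Its laws under $\PP_\gamma$ are therefore tight as random probability measures. We have just identified their only possible limit, so they converge in probability to the law of $(B,H)$.

The process $H$ is strictly increasing and unbounded. Convergence of nondecreasing functions to it at rational times thus implies locally uniform convergence of the inverses. As $B$ is continuous, the first claim follows from \eqref{clock} by composition.
\end{proof}

\section{From a stationary to an arbitrary start}\label{s:start}

Let $\gamma^0$ be a polymer with head at the origin, depending measurably on $g$. Let $\P^0$ be the annealed law of the chain started from it.

\begin{prop}\label{p:forget}
There is a deterministic $t_1 \le K$ such that, with $S = t_1 + m\ee$, the following hold under $\P^0$.
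\begin{enumerate}
\item The law of $(g,\he_S)$, recentred at $\hX_S$, is at total variation distance $o(1)$ from $\Q$.
\item $R^{-1}\sup_{s \le S}|\hX_s|$ and $A(S)/T$ tend to $0$ in probability.
\end{enumerate}
\end{prop}
\begin{proof}
Let $q_t$ be the density of $\he_t$ modulo $N$ with respect to $\mu$, in a good environment. By (G1), $\|q_0\|^2 = 1/\mu(\gamma^0) \le e^{L^2}$. By \eqref{nash} with $r = 1$,
$$
\frac{\d}{\d t}\|q_t\|^2 = -2\cE(q_t) \le -2\big(K^{-1}\|q_t\|^2 - 1\big).
$$
Hence $\|q_{t_1}\|^2 \le K$ for some deterministic $t_1 \le K$. By Lemma~\ref{l:speed}, there is $r_1 \le K$ such that $|\hX_{t_1}| \le r_1$ outside a negligible event.

Let $f(g,\gamma) \in [0,1]$ be invariant under joint translations, and let $\vp(\gamma) = \EE_\gamma[f(g,\he_{m\ee})]$. Then $\vp = m^{-1}Gf$, where $G$ has parameters $(0,0,m)$. So $\cE(\vp) \le m^{-1}\langle f,\vp \rangle \le N^d/m$, and $\E[\cE_x(\vp)] \le K/m$ for every $x$. Applying Proposition~\ref{p:poincare} along lattice paths, we get
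$$
\E\Big[\sum_{|x| \le r_1} \mu_x\big(|\vp - \mu_0(\vp)|^2\big) \, ; \, g \text{ good}\Big] \le K/m .
$$
With the bound on $\|q_{t_1}\|$ and the Cauchy--Schwarz inequality, this gives
$$
\E^0|\vp(\he_{t_1}) - \mu_0(\vp)| \le Km^{-1/2} + o(1),
$$
uniformly in $f$. By stationarity, $\E[\mu_0(\vp)] = \int f \, \d\Q$. This proves (1).

With probability tending to one, $S$ and $\sup_{s \le S}|\hX_s|$ are at most $N_0$. By \eqref{conc}, the probability that $\max_{|x| \le N_0}\tau_x \le T^{1/2}$ tends to one as well. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:scaling}]
The head of $\eta$ jumps at rate at most $2d$, and $N/T \to \infty$. With probability tending to one, uniformly in $g$ and in the initial polymer, $\eta$ therefore stays away from the boundary of $\T$ up to any fixed multiple of $T$. So it is enough to prove Theorems~\ref{t:scaling} and~\ref{t:aging} in the $N$-periodic environment.

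Let $\gamma^0$ attain the maximum in the statement. By the Markov property and Propositions~\ref{p:joint} and~\ref{p:forget}(1), the law under $\PP_{\gamma^0}$ of $R^{-1}(X_{A(S)+Tt} - X_{A(S)})_{t \ge 0}$ converges in probability to that of $B \circ H^{-1}$. This limit is continuous, so Proposition~\ref{p:forget}(2) allows us to remove the shift by $A(S)$.
\end{proof}

\section{Aging}\label{s:aging}

We now assume that $\alpha < 1$. By the arcsine law for subordinators \cite[Chapter~III]{Ber}, $H$ jumps over $[s,t]$ with probability $\Asl_\alpha(s/t)$. Let $\kappa = \rho(\theta)/4$. We call a site $x$ \emph{deep} if $\tau_x \ge e^{(\theta-\kappa)L}$, and \emph{shallow} otherwise. Let $\mathcal{O}(s,t)$ be the event that $\{X_v : sT \le v \le tT\}$ has diameter at most $N_0$, and let
$$
q(\gamma) = \sup_{v \ge 0} \PP_\gamma\big[X_v \text{ is shallow}, \ |X_v - X_0| \le N_0\big].
$$

\begin{lem}\label{l:aging}
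For $0 < s < t$, the following hold under $\oP$.
\begin{enumerate}
\item The probability of $\mathcal{O}(s,t)$ is at least $\Asl_\alpha(s/t) - o(1)$.
\item $T^{-1}\int_0^{tT} q(\eta_v) \, \d v$ tends to $0$ in probability.
\item With probability tending to one, for every $v \in [sT,tT]$, any two deep sites within $N_0$ of $X_v$ are within $2L$ of each other.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{t:aging}]
Let $\gamma^0$ attain the maximum in the statement. By Proposition~\ref{p:forget} and the continuity of $\Asl_\alpha$, the lemma also holds under $\P^0$. For $0 < s' < s$, we apply the Markov property at a time $v \in [s'T,sT]$ and average over $v$:
$$
\P^0[X_{sT} \text{ is shallow}] \le \frac{1}{(s-s')T} \, \E^0\int_{s'T}^{sT} q(\eta_v) \, \d v + \P^0[\mathcal{O}(s',s)^c].
$$
Letting $L \to \infty$ and then $s' \to s$, we see that $X_{sT}$ is deep with probability tending to one. The same is true of $X_{tT}$. By parts (1) and (3), the variable $p_L = \PP_{\gamma^0}[|X_{tT} - X_{sT}| \le 2L]$ then satisfies $\liminf \E[p_L] \ge \Asl_\alpha(s/t)$.

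On the other hand, $B \circ H^{-1}$ takes equal values at $s$ and $t$ with probability $\Asl_\alpha(s/t)$. By the convergence proved in section~\ref{s:start}, the positive part of $p_L - \Asl_\alpha(s/t)$ tends to $0$ in probability. The two bounds together show that $p_L \to \Asl_\alpha(s/t)$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:aging}]
By Proposition~\ref{p:joint}, the event $A(Cn) > tT$ has probability close to one when the constant $C$ is large.

(1) We show that each jump of the limiting clock is produced in a subexponential time. Cut the time axis of $\he$ into \emph{cells} of length $m' = Lm$, and let $a_j$ be the increment of $A/T$ over the $j$-th cell. For $y \ge 0$,
$$
1 - e^{-m'y} \le \min(1,m'y) \le \frac{(m+m')y}{1+my}.
$$
We integrate this against $\sigma$, with $k = 0$ and $\lambda = 1/T$. Lemma~\ref{l:exponent} gives
$$
\oE[1 - e^{-a_j}] \le (1+L)(1-\ou(m)) = (1+o(1)) \, m'/n .
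$$
Group the cells into \emph{stretches} of $\lfloor \delta n/m' \rfloor$ cells. With sums taken over one stretch, define its defect as
$$
\sum_j (1 - e^{-a_j}) - \big(1 - e^{-\sum_j a_j}\big).
$$
Since $\sum_j a_j$ converges in law to $H(\delta)$, the expected defect is at most $\delta - (1-e^{-\delta}) + o(1) \le \delta^2$. Suppose that a boundary between two cells splits the stretch into two parts, on each of which $A/T$ increases by at least $\eps$. Then the defect is at least $(1-e^{-\eps})^2$. The probability that this occurs in one of the first $\lceil C/\delta \rceil$ stretches is therefore $O(\delta)$, for fixed $C$ and $\eps$.

By Proposition~\ref{p:joint}, with probability at least
$$
\Asl_\alpha\Big(\frac{s-\eps}{t+\eps}\Big) - P[H(C) \le t+\eps] - o(1),
$$
the clock $A/T$ crosses all of $[s-\eps,t+\eps]$ during one of these stretches. If that stretch has no split as above, then $[s,t]$ is crossed within a single cell. By Lemma~\ref{l:speed}, the range of the head during each cell has diameter at most $Km' \le N_0$, outside a negligible event. We conclude by letting $\delta \to 0$, then $C \to \infty$ and $\eps \to 0$.

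(2) Modulo $N$, the semigroup $(P_v)$ of $\eta$ is a symmetric Markov semigroup on $L^2(w)$. Stein's maximal theorem \cite[Chapter~III]{Ste} states that for such semigroups, $f \mapsto \sup_v |P_v f|$ is bounded on $L^2$ by a universal constant. We apply it to the indicator that the head is shallow and within $N_0$ of $N\Z^d$. This gives
$$
\E\Big[\sum_{\gamma_1 = 0} w(\gamma) q(\gamma)^2\Big] \le O(N_0^d) \, \E[\tau_0 \, ; \, 0 \text{ is shallow}] \le e^{(1-\alpha)(\theta-\kappa)L + L\Lambda(\alpha) + o(L)} .
$$
The right side equals $e^{-(1-\alpha)\kappa L + o(L)} \, T/n$. By \eqref{clock} and stationarity,
$$
\oE\int_0^{A(Cn)} q(\eta_v)^2 \, \d v = Cn \, \oE[\tau_0 \, q(\he_0)^2] = o(T),
$$
and the claim follows.

(3) By Markov's inequality applied to $\tau_x^\alpha$, a site is deep with probability at most $e^{-3L\rho(\theta)/4 + o(L)}$. The variables $\tau_x$ and $\tau_y$ are independent when $2L < |x-y| \le 4N_0$. The ball of radius $2N_0$ around the origin thus contains two deep sites more than $2L$ apart with probability at most $e^{-3L\rho(\theta)/2 + o(L)} = o(1/n)$. By stationarity, with probability tending to one, there is no such pair within $2N_0$ of $\hX_j$ for any integer $j \le Cn$. Lemma~\ref{l:speed} takes care of the intermediate times.
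\end{proof}

\section{Appendix}

Here the environment is the original one. We use the Gaussian concentration inequality in the following form: if $f$ is a Lipschitz function of a standard Gaussian vector, then $\E[e^{t(f - \E f)}] \le e^{t^2 \mathrm{Lip}(f)^2/2}$ for all real $t$. The logarithm of a partition function of length $L$ has Lipschitz constant at most $\beta\sqrt{L}$. Let $Z_L(y)$ be the part of $Z_L$ that comes from polymers with $\gamma_L = y$, and let $z_L = e^{-L\ff} Z_L(0)$.

\begin{lem}\label{l:static}
The limits defining $\ff$ and $\Lambda(a)$, for $a \ge 0$, exist and are unchanged if $Z_L$ is replaced by $Z_L(0)$. One has $0 \le \Lambda(a) \le a^2\beta^2/2$, so that $0 < \rho(\theta) \le \theta$. Moreover,
$$
\E[\min(1,e^{-\theta L}\tau_0)] \ge e^{-L\rho(\theta) + o(L)}.
$$
\end{lem}
\begin{proof}
Bridges can be concatenated, so $\E[\log Z_L(0)]$ and $\log\E[Z_L(0)^a]$ are superadditive in $L$. This gives the limits for $Z_L(0)$. By symmetry, $Z_{2L}(0)$ dominates a product of two independent copies of $Z_L(y)$, for any $y$. Moreover,
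$$
Z_L(0) \le Z_L \le (2L)^d \max_y Z_L(y).
$$
By concentration, $\E[\max_y \log Z_L(y)] \le \max_y \E[\log Z_L(y)] + o(L)$. We also have $\E[\max_y Z_L(y)^a] \le (2L)^d \max_y \E[Z_L(y)^a]$. Hence $Z_L$ has the same limits. The bounds on $\Lambda$ follow from Jensen's inequality and concentration.

For the last claim, fix $b$. The variable $\tau_0$ dominates a product of $\lfloor L/b \rfloor$ independent copies of $z_b$ and of one independent factor of length less than $b$. Let $I$ be the Cram\'er transform of $\log z_b$. By Cram\'er's theorem and the minimax theorem,
\begin{align*}
\liminf_{L \to \infty} \frac1L \log \E[\min(1,e^{-\theta L}\tau_0)] & \ge \frac1b \sup_x \min_{0 \le a \le 1} \big( a(x - b\theta) - I(x) \big) \\
& = \min_{0 \le a \le 1} \Big( \frac1b \log \E[z_b^a] - a\theta \Big).
\end{align*}
As $b \to \infty$ along powers of two, $b^{-1}\log\E[z_b^a]$ increases to the continuous function $\Lambda(a)$. By Dini's theorem, the convergence is uniform on $[0,1]$, and the claim follows.
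\end{proof}

Since $\E[\log\tau_0] = o(L)$, concentration also shows that for each $\eps > 0$ and large $L$,
\begin{equation}\label{conc}
\P[\tau_0 > e^{\eps L}] \le e^{-\eps^2L/(4\beta^2)}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:good}]
Condition (G1) fails with probability at most $2L e^{-L^{4/3}/2}$. The two other conditions are monotone in $K_0$. By a diagonal argument, it suffices to treat $K_0 = e^{\eps L}$ for each fixed $\eps > 0$.

For (G3), take the radii $r = 10Lj$ with $1 \le j \le L$. The corresponding shells depend on disjoint sets of variables. By \eqref{conc}, each one fails with probability at most $e^{-cL}$, for some $c > 0$. They all fail with probability at most $e^{-cL^2}$.

For (G2), we first show that for every fixed $t > 0$,
\begin{equation}\label{negmom}
\E[z_l^{-t}] \le e^{o(l)} \qquad (l \to \infty).
\end{equation}
Fix $\delta > 0$, an integer $b$ with $\E[\log z_b] \ge -\delta b$, and $r$ sites $y_1,\ldots,y_r$ at mutual distances larger than $2b$. Consider the bridges of length $l$ that go from $0$ to $y_j$ along a prescribed route, continue with successive bridges of length $b$ at $y_j$, and return to $0$ along a prescribed route. We take the two routes of length bounded independently of $l$. Let $e^{Y_j}$ be the contribution of these bridges to $z_l$, and let $Y = r^{-1}\sum_j Y_j$. Then $\log z_l \ge Y$ and $\E[Y] \ge -\delta l - O(1)$. Apart from $O(1)$ layers, the $Y_j$ depend on disjoint sets of variables, so $\mathrm{Lip}(Y)^2 \le \beta^2 l/r + O(1)$. Hence
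$$
\log\E[z_l^{-t}] \le t\delta l + \frac{t^2\beta^2 l}{2r} + O(1).
$$
As $\delta$ and $r$ are arbitrary, this proves \eqref{negmom}.

The variables $\zeta_j(x)$ are independent, and the lengths of the blocks tend to infinity. By \eqref{negmom} and Markov's inequality, a given product in (G2) is smaller than $e^{-\eps L}$ with probability at most $e^{-t\eps L + o(L)}$. There are at most $L^2$ such products, and $t$ is arbitrary.
\end{proof}

\end{document}
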